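\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{NamedTheorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Mean}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Two primes, with almost-primes at every distance]{Bounded length intervals containing two primes, with almost-primes at every distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Maynard showed, assuming that the primes have level of distribution $\theta>1/2$, that for each fixed $k$ infinitely many intervals of bounded length contain two primes and $k$ integers with $O_\theta(k^2)$ prime factors. We show unconditionally that all values of $k$ can be treated at once, with consecutive almost-primes having at most $(e+o(1))\log k$ prime factors. More precisely, for every large $H$ there are infinitely many $n$ such that $(n,n+H]$ contains at least $(1/4-o(1))\log H$ primes and, for every $k\ge H$, each of $n+1,\dots,n+k$ has at most $e\log k+\frac52\log\log k$ prime factors. Even without the primes, such a statement was known only with a bound $C\log k$ for an unspecified constant $C$. Our bound is best possible up to a factor $e\log 2=1.88\dots$.
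\end{abstract}
\maketitle

\section{Introduction}
We study how few prime factors the integers surrounding a cluster of primes can have. Let $\Omega(m)$ denote the number of prime factors of $m$, counted with multiplicity.

Maynard \cite{MaynardI} assumed that the primes have level of distribution $\theta\in(1/2,0.99)$, and deduced that for each $k$ there are infinitely many intervals of bounded length containing two primes and $k$ integers with at most
\begin{equation}\label{eq:Source}
r=\frac{240k^2}{(2\theta-1)^3}
\end{equation}
prime factors each. After the work of Zhang \cite{Zhang}, unconditional results of this kind were given by Pintz \cite{Pintz} and Maynard \cite{MaynardII}. The method of Maynard \cite{MaynardSmall} and Tao then showed that infinitely many intervals of length $H$ contain $(1/4-o(1))\log H$ primes. The constant $1/4$ has since been increased slightly (see \cite{Polymath,Stadlmann}).

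One can therefore take $r=1$, but only by making the interval exponentially long in $k$ and giving up control over where the $k$ integers lie. In \cite{MaynardI} they lie at places chosen in advance, and this is the problem we consider. Recall that $\{h_1,\dots,h_k\}$ is \textit{admissible} if it misses a residue class modulo every prime. Heath-Brown \cite{HeathBrown} showed that for a fixed admissible set there are infinitely many $n$ with
\begin{equation}\label{eq:HB}
\max_{i\le k}\Omega(n+h_i)\le \frac{2\log k}{\log 2}+O(1),\qquad \frac{2}{\log 2}=2.885\dots.
\end{equation}
The refinements in \cite{HoTsang,Chen} affect only the term $O(1)$, and these results produce no primes.

In all of this work $k$ is fixed before $n$ is chosen. Erd\H{o}s \cite{Erdos} asked for a single $n$ which serves for every $k$. The following is part of one of his conjectures (see \cite[Conjecture 4]{Lau}).
\begin{cnjctr}[Erd\H{o}s]
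For each $\epsilon>0$ there is a $k_0$ such that infinitely many $n$ satisfy $\Omega(n-k)\le(1+\epsilon)\log k/\log 2$ for all $k_0\le k<n$.
\end{cnjctr}
The constant $1/\log 2$ cannot be reduced, since one of any $k$ consecutive integers is divisible by a power of $2$ exceeding $k/2$. Tao and Ter\"av\"ainen \cite{TaoTeravainen} found infinitely many $n$ with $\Omega(n+k)\ll k$ for all $k\ge1$. The best result so far is that of Lau \cite{Lau}, who obtained
\begin{equation}\label{eq:Lau}
\Omega(n+k)\le C\log k\qquad\text{for all }k\ge 2
\end{equation}
with an unspecified constant $C$, and separately the same bound for $\Omega(n-k)$.

We prove \eqref{eq:Lau} with $e+o(1)$ in place of $C$, on both sides of $n$ at once, and with as many primes as we wish at a bounded distance from $n$. The constant $e=2.718\dots$ is smaller than the one in \eqref{eq:HB}, although $k$ is no longer fixed. We do not reach the constant conjectured by Erd\H{o}s.

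\section{Initial Estimates}
We assume no unproved hypothesis. Our sieve has unbounded dimension, and the usual form of the Bombieri--Vinogradov theorem saves too little for it, so we treat characters of small and large conductor separately.

Let $\vartheta(m)=\log m$ if $m$ is prime and $\vartheta(m)=0$ otherwise. For a Dirichlet character $\chi$ put
\[\Theta(x;\chi)=\max_{y\le 3x}\Bigl|\sum_{m\le y}\vartheta(m)\chi(m)\Bigr|.\]
By the Landau--Page theorem there is an absolute $c_1>0$ such that the $L$-functions of the primitive characters of modulus at most $P$ have between them at most one zero in $[1-c_1/\log P,1)$. Call $P$ \textit{good} if they have none in the interior of this interval. There are arbitrarily large good $P$, by an argument of Maier \cite{Maier}: if $P$ is not good, increase it until the offending zero is the left endpoint.

Below, $\sum^*$ denotes a sum over the primitive characters modulo $q$.
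\begin{NamedTheorem}[Gallagher's theorem]
There are absolute constants $c_2,c_3>0$ such that if $P$ is good and $\exp(\sqrt{\log 3x})\le P\le x^{c_2}$, then
\begin{equation}\label{eq:Gallagher}
\sum_{1<q\le P}\sideset{}{^*}\sum_{\chi}\Theta(x;\chi)\ll x\exp\Bigl(-c_3\frac{\log x}{\log P}\Bigr).
\end{equation}
\end{NamedTheorem}
\begin{NamedTheorem}[The Bombieri--Vinogradov theorem for large conductors]
For $2\le P\le Q\le x$,
\begin{equation}\label{eq:BV}
\sum_{P<q\le Q}\frac1{\phi(q)}\sideset{}{^*}\sum_{\chi}\Theta(x;\chi)\ll\Bigl(\frac xP+x^{5/6}+x^{1/2}Q\Bigr)(\log x)^5.
\end{equation}
\end{NamedTheorem}
The first is \cite[Theorem 7]{Gallagher}, in the form given in \cite[Lemma 4.3]{MontgomeryVaughan}; for good $P$ the term from an exceptional zero is absorbed in the bound. For the second see \cite[Chapter 28]{Davenport}.

Throughout, $x$ is large and we write
\[L=\log x,\qquad w=L^{1/2},\qquad u_p=\frac{\log p}{L},\qquad R(k)=e\log k-\tfrac32\log\log k.\]
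For $k\ge3$ the function $R(k)$ is increasing and is at least $\log k$. We let $\Omega^*(m)$ be the number of prime factors of $m$ exceeding $w$, counted with multiplicity, and we let $v_p$ be the $p$-adic valuation.

We also use two elementary bounds. Mertens' estimates give
\begin{equation}\label{eq:Mertens}
\sum_{p\le x}\frac{\min(1,yu_p)}{p}\le\log y+O(1)\qquad(y\ge1).
\end{equation}
If $G$ is completely multiplicative and $1\le G(p)<p$, then $\mu*G\ge0$, and so
\begin{equation}\label{eq:Mult}
\sum_{m\le y}G(m)\le y\sum_{d\le y}\frac{(\mu*G)(d)}{d}\le y\prod_{p\le y}\Bigl(1+\frac{G(p)-1}{p-G(p)}\Bigr).
\end{equation}

\section{Statement of Results}
\begin{thrm}\label{thrm:Main}
Let $\epsilon>0$, and let $H$ be sufficiently large in terms of $\epsilon$. There are infinitely many positive integers $n$ with all of the following properties.
\begin{enumerate}
\item The interval $(n,n+H]$ contains at least $(1/4-\epsilon)\log H$ primes.
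\item For $1\le |j|\le H$ we have $\Omega(n+j)\le e\log H$.
\item For every integer $j>-n$ with $|j|>H$ we have
\[\Omega(n+j)\le e\log |j|+\tfrac52\log\log |j|.\]
\end{enumerate}
In particular, there are an absolute constant $C$ and infinitely many $n$ such that, for all $k\ge1$ simultaneously, the interval $[n,n+k+C]$ contains two primes and $k$ other integers, each with at most $e\log k+\frac52\log\log 3k+C$ prime factors.
\end{thrm}
Compared with \eqref{eq:Source}, there is no hypothesis, $n$ does not depend on $k$, and the length of the interval is optimal up to an additive constant. For consecutive integers the number of prime factors is optimal up to a factor $e\log 2+o(1)$.

The theorem comes from a result in which the number of shifts is unrestricted and each shift has its own bound.
\begin{thrm}\label{thrm:General}
Let $\epsilon>0$. There are a constant $C$ and an unbounded set $\mathcal{X}$ of positive reals, depending only on $\epsilon$, with the following property. Fix a finite set $\cH_1$ of at least $C$ integers, and let $x\in\mathcal{X}$ be sufficiently large. Let $W\le\exp(L^{2/3})$ be a positive integer whose prime divisors are exactly the primes $p\le w$, and let $n_0$ satisfy $(n_0+h,W)=1$ for all $h\in\cH_1$. For each integer $h$ with $|h|\le x$ let $k_h\in[3,\infty]$ be given, subject only to
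\begin{equation}\label{eq:Budget}
\sum_{|h|\le x}\frac1{k_h}\le1.
\end{equation}
Then there is an integer $n\in(x,2x]$ with $n\equiv n_0\pmod W$ such that $n+h$ is prime for at least $(1/4-\epsilon)\log\#\cH_1$ values of $h\in\cH_1$, and
\[\Omega^*(n+h)\le R(k_h)+C\qquad\text{whenever }k_h<\infty.\]
\end{thrm}
For example, let $\cH_1$ be a large fixed admissible set of size $k$, and take $k_h=k$ on $\cH_1$ and $k_h=\infty$ elsewhere. Then we may replace the right side of \eqref{eq:HB} by $R(k)+O_\epsilon(1)$, and require $(1/4-\epsilon)\log k$ of the $n+h_i$ to be prime.

\section{Proof of Theorem \ref{thrm:Main}}
We say that a function $\nu$ on the integers has \textit{type} $(\alpha_1,\alpha_2)$ if
\[\nu(n)=\sum_{q\le x^{\alpha_1}}\sum_{b\bmod q}c(q,b)\one_{n\equiv b\ (\mathrm{mod}\ q)},\qquad\text{with }\sum_{b\bmod q}|c(q,b)|\le x^{\alpha_2}\text{ for each }q.\]
To control high powers of small primes we need a slightly stronger form of Theorem \ref{thrm:General}, which we prove in the next section.
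\begin{prpstn}\label{prpstn:Main}
In Theorem \ref{thrm:General} we can choose $C$, $\mathcal{X}$ and a constant $\kappa=\kappa(\epsilon)\in(0,1/100]$ so that the following also holds. Let $V^*\ge0$ have type $(50\kappa,50\kappa)$, with all its moduli composed of primes $p\le w$. Suppose that the mean value of $V^*$ on the class $n_0\pmod W$ is at most $\kappa$. Then at least $x^{1-3\kappa}$ integers $n$ satisfy the conclusions of Theorem \ref{thrm:General}, together with $V^*(n)<1$ and
\begin{equation}\label{eq:Far}
\Omega^*(n+h)\le\frac{\log(k_hL^2)}{\log3}\qquad\text{whenever }L^2<k_h<\infty.
\end{equation}
\end{prpstn}
As in \cite{TaoTeravainen,Lau}, we make $n$ highly divisible, so that the small prime factors of $n+j$ are those of $j$. We alter this at a few primes to leave room for primes near $n$. Let $\cH_1$ be the set of primes in $(3H/4,H]$. For $p\le w$ let $p^{a_p}$ be the least power of $p$ exceeding $3L^{20}$, and put $W=\prod_{p\le w}p^{a_p}=\exp(O(L^{1/2}))$. Choose $n_0$ so that
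\[n_0\equiv0\pmod{p^{a_p}}\quad(p\notin\cH_1),\qquad 2n_0\equiv1\pmod{p^{a_p}}\quad(p\in\cH_1).\]
If $h,p\in\cH_1$ then $2h+1$ is odd and lies strictly between $p$ and $3p$, so $p\nmid 2h+1$. Hence $(n_0+h,W)=1$ for $h\in\cH_1$.

For $j\ne0$ put
\[\sigma(j)=\Omega(|j|)+\sum_{p\in\cH_1}v_p(2j+1).\]
If $n\in(x,2x]$ and $n\equiv n_0\pmod W$, then
\begin{equation}\label{eq:Split}
\Omega(n+j)\le\sigma(j)+\Omega^*(n+j)\qquad(1\le|j|\le L^{20}).
\end{equation}
We have $e^{11/(10e)}<3/2$ and $e^{11/e}<58$. H\"older's inequality with exponents $11/10$ and $11$, followed by \eqref{eq:Mult}, therefore gives
\begin{equation}\label{eq:SigmaMean}
\sum_{1\le|j|\le y}e^{\sigma(j)/e}\ll y(\log y)^{5/11}\qquad(y\ge2),
\end{equation}
uniformly for large $H$. The sum over $p$ in $\sigma(j)$ is at most $\log(2|j|+1)/\log(3H/4)$. Thus for large $H$ we also have
\begin{equation}\label{eq:SigmaCrude}
\sigma(j)\le\tfrac32\log\max(|j|,H),\qquad\sum_{1\le|j|\le y}1.9^{\sigma(j)}\ll y^{1.01}.
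\end{equation}

We take $k_0=\infty$ and
\[k_j=\begin{cases}
H(\log H)^{0.46}e^{-\sigma(j)/e},&1\le|j|\le H,\\
|j|(\log|j|)^{1.46}e^{-\sigma(j)/e},\qquad&H<|j|\le L^{20},\\
|j|^{1.1},&L^{20}<|j|\le x.
\end{cases}\]
By \eqref{eq:SigmaCrude} we have $k_j\ge\max(|j|,H)^{0.4}\ge3$. By \eqref{eq:SigmaMean} and a dyadic decomposition,
\[\sum_j\frac1{k_j}\ll(\log H)^{5/11-0.46}+L^{-2}.\]
Since $5/11<0.46$, condition \eqref{eq:Budget} holds when $H$ and $x$ are large.

Next let $g=\mu*1.9^{\Omega}$, so that $0\le g(d)\le d$, and put
\[V^*(n)=\sum_{L^{20}<|j|\le x^{40\kappa}}|j|^{-1.02}\sum_{\substack{d\mid n+j,\ d\le x^{50\kappa}\\ p\mid d\Rightarrow p\le w}}g(d).\]
This has type $(50\kappa,50\kappa)$. On the class $n_0\pmod W$, the mean of the inner sum is at most
\[1.9^{\sigma(j)}\prod_{p\le w}\Bigl(1+\frac{0.9}{p-1.9}\Bigr)\ll1.9^{\sigma(j)}\log L.\]
Here $1.9^{\sigma(j)}$ accounts for $(n+j,W)$ and the product for any further powers of the primes $p\le w$. By \eqref{eq:SigmaCrude}, the mean of $V^*$ on this class is $O(L^{-0.2}\log L)$. Proposition \ref{prpstn:Main} now supplies at least $x^{1-3\kappa}$ integers $n$.

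We discard two sets of $n$. The first consists of those for which some $n+j$ with $|j|\le x^{40\kappa}$ has a divisor $d>x^{50\kappa}$ composed of primes $p\le w$. There are at most $(2L)^w=x^{o(1)}$ possible $d\le3x$, so this set has at most $x^{1-10\kappa+o(1)}$ elements. The second consists of those with $\Omega(n+j)>e\log|j|$ for some $j$ with $x^{40\kappa}<|j|\le x$. Since $e\log(3/2)>1.1$, its size is at most
\[\sum_{|j|>x^{40\kappa}}|j|^{-1.1}\sum_{m\le3x}(3/2)^{\Omega(m)}\ll x^{1-4\kappa}L.\]
Some $n$ therefore remains, and we check that it has the required properties.

As $\#\cH_1\gg H/\log H$, property (1) holds with $2\epsilon$ in place of $\epsilon$, which suffices. For $1\le|j|\le H$, \eqref{eq:Split} gives
\[\Omega(n+j)\le\sigma(j)+R(k_j)+C\le e\log H+\bigl(0.46e-\tfrac32\bigr)\log\log H+O_\epsilon(1).\]
Since $0.46e<3/2$, this gives (2). For $H<|j|\le L^{20}$ we find in the same way that
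\[\Omega(n+j)\le e\log|j|+\bigl(1.46e-\tfrac32\bigr)\log\log|j|+O_\epsilon(1).\]
Since $1.46e-3/2<2.47$, this gives (3) in that range.

Suppose that $L^{20}<|j|\le x^{40\kappa}$. As $V^*(n)<1$ and $n$ is not in the first discarded set, $n+j$ has at most $1.02\log|j|/\log1.9<1.6\log|j|$ prime factors $p\le w$. By \eqref{eq:Far} it has at most $1.2\log|j|/\log3<1.1\log|j|$ others, and $2.7<e$. The range $x^{40\kappa}<|j|\le x$ was dealt with by the second discarded set. Finally, if $|j|>x$ and $j>-n$, then $\Omega(n+j)\le\log(3|j|)/\log2\le e\log|j|$. Letting $x\to\infty$ in $\mathcal{X}$ proves Theorem \ref{thrm:Main}.

\section{Proof of Theorem \ref{thrm:General}}
We prove Proposition \ref{prpstn:Main}, which contains Theorem \ref{thrm:General}.

As in \cite{MaynardI}, we weight $n$ by a square $\Lambda(n)^2$ and subtract a penalty whenever a shift has too many prime factors. Our $\Lambda$ is a truncated product with one factor for each shift, as in \cite{MaynardSmall}, and different shifts are sifted to different depths, as in \cite{TaoTeravainen,Lau}. The main difference is in the factors. Each is an indicator function which limits the number of prime factors at every scale, and we convert their product into a short divisor sum by truncating its orthogonal expansion. Shift $h$ then uses a proportion $O(1/k_h)$ of the available level, which is the reason for \eqref{eq:Budget}.

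We may assume that $\epsilon$ is small, and it is enough to find $(1/4-O(\epsilon))\log M$ primes, where $M=\#\cH_1$. Choose $\kappa>0$ with
\[100\kappa\le\min(\epsilon,c_2),\qquad \exp(-c_3/(100\kappa))\le\epsilon,\]
and let $\mathcal{X}$ be the set of $x$ for which $P=x^{100\kappa}$ is good. We take $M$ and a further constant $C_1$ to be large in terms of $\epsilon$, and then let $x\to\infty$ in $\mathcal{X}$. Implied constants are absolute unless they have a subscript $\epsilon$; in particular they never depend on $M$ or $C_1$. All terms $o(1)$ are uniform in $W$, $n_0$, $V^*$ and the $k_h$.

\subsection{Sums over residue classes}
Write $\sum'$ for a sum over $x<n\le2x$ with $n\equiv n_0\pmod W$. To describe mean values of periodic functions, we regard $n$ as a random element of $\prod_p\mathbb{Z}_p$ with independent components, uniformly distributed subject to $n\equiv n_0\pmod W$. Let $\Mean$ denote the expectation. For $i\in\cH_1$, let $\Mean_i$ denote the expectation when each component is also conditioned on $p\nmid n+i$.

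By the divisor bound, a product of functions of types $(\alpha_1,\alpha_2)$ and $(\alpha_1',\alpha_2')$ has type $(\alpha_1+\alpha_1',\alpha_2+\alpha_2'+o(1))$.
\begin{lmm}\label{lmm:Transfer}
If $\nu\ge0$ has type $(1/2-\epsilon,60\kappa)$ and $i\in\cH_1$, then
\[\sideset{}{'}\sum\nu(n)=\frac xW\bigl(\Mean\nu+o(1)\bigr),\qquad\sideset{}{'}\sum\vartheta(n+i)\nu(n)=\frac x{\phi(W)}\bigl((1+O(\epsilon))\Mean_i\nu+o(1)\bigr).\]
\end{lmm}
\begin{proof}
The first formula follows by counting each residue class with error $O(1)$. For the second we expand in characters. When $n+i$ is a prime exceeding $x/2$,
\[\nu(n)\one_{n\equiv n_0\ (\mathrm{mod}\ W)}=\sum_{q\le Wx^{1/2-\epsilon}}\sideset{}{^*}\sum_\chi c_\chi\,\chi(n+i),\qquad c_\chi=\frac{\Mean_i[\nu(n)\overline\chi(n+i)]}{\phi(W)}.\]
The term $q=1$ gives the main term. Since $\nu\ge0$, we have $|c_\chi|\le\Mean_i\nu/\phi(W)$. By \eqref{eq:Gallagher}, the terms with $1<q\le P$ therefore contribute $O(\epsilon x\Mean_i\nu/\phi(W))$.

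The indicator of a class modulo $q'$ contributes to $c_\chi$ only if $q\mid q'$, and then contributes at most $1/\phi(q')$. Hence $|c_\chi|\le x^{60\kappa+o(1)}/\phi(q)$. By \eqref{eq:BV}, the terms with $q>P$ contribute at most $x^{1-40\kappa+o(1)}=o(x/W)$.
\end{proof}
Our penalties are built from the following majorant. It rests on the device, going back to Erd\H{o}s \cite{ErdosDivisor}, of splitting off the smallest prime factors of an integer. For $a\in\{e,3\}$ and an integer $t\ge0$, let $\beta_t=\beta_{a,t}$ be the completely multiplicative function with
\[\beta_t(p)=a\exp\bigl(2\epsilon^{-1}\min(2,tu_p)\bigr)\qquad(w<p\le x^{1/2}),\]
and $\beta_t(p)=1$ for other $p$. Put
\[G_a(m)=e^{4/\epsilon}\sum_{t\ge0}2^{-t}\sum_{d\mid m,\ d\le x^\epsilon}(\mu*\beta_t)(d).\]
The coefficients are non-negative and at most $O_\epsilon(1)^{L/\log w}$, so $G_a$ has type $(\epsilon,o(1))$.
\begin{lmm}\label{lmm:Majorant}
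For $1\le m\le3x$ we have $G_a(m)\ge a^{\Omega^*(m)}$.
\end{lmm}
\begin{proof}
List the prime factors of $m$ exceeding $w$ in increasing order, with multiplicity. Let $d_0$ be the longest initial product which is at most $x^\epsilon$, and let $t$ be the number of primes left over. If $t\ge1$, the first of these, $p'$ say, satisfies $tu_{p'}\le2$ and $d_0p'>x^\epsilon$. So in all cases $tu_p\le2$ for $p\mid d_0$, and $t\log d_0/L\ge t\epsilon-2$. Keeping only this $t$ and the divisors of $d_0$, we get
\[G_a(m)\ge e^{4/\epsilon}2^{-t}\beta_t(d_0)\ge a^{\Omega(d_0)}(e^2/2)^t\ge a^{\Omega^*(m)}.\qedhere\]
\end{proof}

\subsection{Random sets of primes}
By \eqref{eq:Budget}, at least half of the $h\in\cH_1$ have $k_h\ge M/2$. Let $\cI$ be a set of
\[J=\lfloor M/(\log M)^3\rfloor\]
such $h$. We look for primes only at these shifts. The shifts which we sift are those in $\cH=\cI\cup\{h:k_h\le L^2\}$, and $\#\cH\le2L^2$ by \eqref{eq:Budget}.

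Put $z=(2L)^{1/\kappa}\ge L^{100}$. For $h\in\cI$ let $\cP_h$ be the set of primes in $(w,x^{1/2}]$. For $h\in\cH\setminus\cI$ let $\cP_h$ be the set of primes in $(z,x^{1/2}]$, omitting the $O(L^5)$ primes which divide a non-zero difference of elements of $\cH$. Then
\begin{equation}\label{eq:Unsifted}
\sum_{w<p\le x^{1/2},\ p\notin\cP_h}\frac1p\ll_\epsilon1\qquad(h\in\cH).
\end{equation}
Let $K_p$ be the number of $h\in\cH$ with $p\in\cP_h$. These $h$ are distinct modulo $p$, and $K_p\le p^{2\kappa}$. Put
\[\pi_p=\frac1{p-K_p+1}\qquad(w<p\le x^{1/2}),\]
so that $\pi_p=(1+o(1))/p$ and $\sum_p|\pi_p-1/p|=o(1)$.

Let $X_h\subseteq\cP_h$, for $h\in\cH$, be independent random sets, each containing every $p\in\cP_h$ independently with probability $\pi_p$. We use $\Prob$ and $\E$ for this model. We compare it with the sets
\[X_h(n)=\{p\in\cP_h:p\mid n+h\}.\]
Let $\mathcal{D}$ be the event that the $X_h$ are pairwise disjoint. Since $\pi_p/(1-\pi_p)=1/(p-K_p)$, the law of $(X_h(n))_h$ under $\Mean$ is exactly the law of $(X_h)_h$ conditioned on $\mathcal{D}$. The event $\mathcal{D}$ fails with probability at most $\sum_pK_p^2\pi_p^2=o(1)$, whether or not we condition on $X_i=\emptyset$. So for any function $Q\ge0$ of these sets, and $i\in\cI$,
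\begin{equation}\label{eq:Model}
\Mean Q=(1+o(1))\E[Q\one_{\mathcal{D}}],\qquad\Mean_iQ=(1+o(1))\E[Q\one_{\mathcal{D}}\mid X_i=\emptyset].
\end{equation}

We now consider one set $X=X_h$, and write $\|f\|^2=\E|f(X)|^2$. The functions
\[\psi_A(X)=\prod_{p\in A}(\one_{p\in X}-\pi_p)\qquad(A\subseteq\cP_h)\]
form an orthogonal basis, and we write $f=\sum_A\hat f(A)\psi_A$. Put $u(A)=\sum_{p\in A}u_p$. For real $f$, Parseval's identity applied to each difference below gives
\begin{equation}\label{eq:Energy}
\mathcal{E}(f):=\sum_Au(A)\hat f(A)^2\|\psi_A\|^2=\sum_p\pi_pu_p\,\E\bigl(f(X\cup\{p\})-f(X)\bigr)^2.
\end{equation}
If $\|f\|=1$, let $U_f$ be the value of $u(A)$ when $A$ is chosen with probability $\hat f(A)^2\|\psi_A\|^2$. Thus $\E U_f=\mathcal{E}(f)$. For real $\xi$ we define a unitary operator $T_\xi$ by $T_\xi\psi_A=e^{\mathrm{i}\xi u(A)}\psi_A$. We call $f$ \textit{decreasing} if $0\le f(X)\le f(X')$ whenever $X'\subseteq X$.
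\begin{lmm}\label{lmm:Stable}
Let $f$ be decreasing, with $\|f\|=1$.
\begin{enumerate}
\item For every $A$ we have $|\hat f(A)|\le3^{|A|}$.
\item For every $A$ we have $\E[\one_{A\subseteq X}|T_\xi f|^2]\le\prod_{p\in A}(10/p)$.
\item If $1\le a\le3$ and $\gamma_p\ge0$, then
\[\E\Bigl[|T_\xi f|^2\prod_{p\in X}a(1+\gamma_p)\Bigr]\le(2+|\xi|)^{O(1)}\exp\Bigl(O\Bigl(\sum_p\frac{\gamma_p}p\Bigr)\Bigr)\E[a^{|X|}f^2].\]
\end{enumerate}
\end{lmm}
\begin{proof}
For $B\subseteq A$, consider $f_B=f((X\setminus A)\cup B)$ as a function of $X\setminus A$. Then
\begin{equation}\label{eq:Restrict}
\|f_B\|^2\le\|f_\emptyset\|^2\le\prod_{p\in A}(1-\pi_p)^{-1}.
\end{equation}
Since $\hat f(A)=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\E f_B$, this gives (1).

The operator $T_\xi$ is a tensor product over $p$. With $\zeta=e^{\mathrm{i}\xi u_p}$, its factor at $p$ acts on the pair of values at $p\notin X$ and $p\in X$ by the matrix
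\begin{equation}\label{eq:Matrix}
\begin{pmatrix}1-\pi_p+\pi_p\zeta&\pi_p(1-\zeta)\\(1-\pi_p)(1-\zeta)&\pi_p+(1-\pi_p)\zeta\end{pmatrix}.
\end{equation}
The diagonal entries have modulus at most $1$. For $X\supseteq A$ it follows that $T_\xi f$ is a linear combination of the functions $T_\xi f_B$, with coefficients of total modulus at most $3^{|A|}$. By unitarity and \eqref{eq:Restrict}, the expectation in (2) is at most $\prod_{p\in A}9\pi_p/(1-\pi_p)$, which proves (2).

For (3), put $\delta_p=|1-e^{\mathrm{i}\xi u_p}|$. From \eqref{eq:Matrix} and the fact that $f$ is decreasing,
\[|T_\xi f(X)|\le\Pi\sum_{B\subseteq X}f(X\setminus B)\prod_{p\in B}\delta_p,\qquad\text{where }\Pi=\prod_p(1+\pi_p\delta_p).\]
We square this, multiply by $\prod_{p\in X}(1+\gamma_p)$, and expand as a sum over three subsets of $X$. In each value of $f$ we may remove the union of the three subsets, since this can only increase it. With $1+\gamma_p'=(1+\delta_p)^2(1+\gamma_p)$, we obtain
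\[|T_\xi f(X)|^2\prod_{p\in X}(1+\gamma_p)\le\Pi^2\sum_{B\subseteq X}f(X\setminus B)^2\prod_{p\in B}\gamma_p'.\]
Adding a prime $p$ to a set multiplies its probability by $\pi_p/(1-\pi_p)$. The left side of (3) is therefore at most
\[\Pi^2\,\E[a^{|X|}f^2]\prod_p\Bigl(1+\frac{a\gamma_p'\pi_p}{1-\pi_p}\Bigr).\]
Finally $\gamma_p'\ll\delta_p+\gamma_p$, and $\sum_p\delta_p/p\ll\log(2+|\xi|)$ by \eqref{eq:Mertens}.
\end{proof}

\subsection{The factor for an almost-prime}
We shall require the number of prime factors up to a given scale to stay below a slightly curved barrier. This device, and the resulting coefficient $3/2$, come from the study of maxima in branching processes \cite{Bramson}. The same function $R$ gives the expected height of a random recursive tree to within $O(1)$ \cite{AddarioBerryFord}.

We first derive the ballot estimate we need, which is of a standard kind. Let $S_t$ be a random walk from $0$ whose steps are $1$ minus a Poisson variable of mean $1$. For integers $0\le t\le r$ put $D_t=\lfloor\min(t,r-t)^{1/8}\rfloor$.
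\begin{lmm}\label{lmm:Walk}
For $0\le t\le r$ and integers $y\ge-D_t$,
\[\Prob(S_s\ge-D_s\text{ for all }s\le t,\ S_t=y)\ll(1+y+D_t)^2(t+1)^{-3/2}.\]
\end{lmm}
\begin{proof}
We use the bounds
\[\max_y\Prob(S_t=y)\ll(t+1)^{-1/2},\qquad\Prob\bigl(\min_{s\le t}S_s\ge-b\bigr)\ll(1+b)(t+1)^{-1/2}\quad(b\ge0).\]
The first follows from Stirling's formula and the second is the gambler's ruin estimate \cite[Section 5.1]{LawlerLimic}. Both hold for $-S$ as well. If the events $E_1$ and $E_2$ depend on the first and the last $\lfloor t/3\rfloor$ steps respectively, then the first bound, applied to the middle steps, gives
\begin{equation}\label{eq:Thirds}
\Prob(E_1,\ E_2,\ S_t=y)\ll\Prob(E_1)\Prob(E_2)(t+1)^{-1/2}.
\end{equation}
The reversed walk $S_{t-s}-S_t$ has the law of $-S_s$. Hence, for $y\ge0$,
\[\Prob\bigl(S_t=\min_{s\le t}S_s=-y\bigr)\ll(1+y)(t+1)^{-3/2}.\]
Summing over the time and the value of the minimum, we deduce that
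\begin{align}
\Prob(S_s\ge-b-s^{1/8}\text{ for all }s\le t)&\ll\sum_{s=0}^t\frac{(1+b+s^{1/8})^2}{(s+1)^{3/2}(t-s+1)^{1/2}}\nonumber\\
&\ll(1+b)^2(t+1)^{-1/2},\label{eq:Curved}
\end{align}
and likewise for $-S$. Since $D_{t-s}\le D_t+1+s^{1/8}$, the event in the lemma implies both $S_s\ge-s^{1/8}$ and $S_{t-s}-S_t\ge-(y+D_t+1)-s^{1/8}$ for all $s\le t$. Now apply \eqref{eq:Thirds} and \eqref{eq:Curved}.
\end{proof}
\begin{lmm}\label{lmm:Almost}
Let $h\in\cH\setminus\cI$ and $r=r_h=\lceil R(k_h)+C_1\rceil$. There is a decreasing function $f_h$ of $X_h$ with $\|f_h\|=1$ and
\[\mathcal{E}(f_h)+3^{-r}\E[3^{|X_h|}f_h^2]\ll\frac{e^{-C_1/e}}{k_h}.\]
\end{lmm}
\begin{proof}
Put
\[\rho=e^{-1}r^{3/(2r)},\qquad s_t=\tfrac12e^{-\rho(r-t)}\quad(0\le t\le r).\]
As $r$ is large, $1/e\le\rho\le1/2$. We have $\log k_h\le r\le6\log L$, and so $\rho r\ge(r+\frac32\log r)/e\ge\log k_h+C_1/e$. Thus
\begin{equation}\label{eq:Start}
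L^{-3}\ll s_0\le e^{-C_1/e}/k_h.
\end{equation}

The set $X=X_h$ contains no primes below $z$. To treat all $k_h$ alike, we fill this gap with an independent Poisson process $Y$ of intensity $du/u$ on $(s_0,\log z/L]$; this interval may be empty. Let $N_t$ be the number of points of $Y$ and of $\{u_p:p\in X\}$ lying in $[0,s_t]$. Define
\[g_Y(X)=\begin{cases}1,\qquad&N_t\le t+D_t\text{ for }0\le t\le r,\\0,&\text{otherwise.}\end{cases}\]
For each $Y$ this is a decreasing function of $X$. If it is non-zero, then $N_0=0$ and $|X|\le N_r\le r$. Put $q_0=\Prob(N_0=0)$.

The increments $N_t-N_{t-1}$ are independent of each other and of $N_0$. Their joint law is within $O(\sum_{p>z}\pi_p^2)=O(1/z)$ in total variation of that of independent Poisson variables with the same means. By \eqref{eq:Start} this error is negligible in what follows. By the prime number theorem the means are $\rho+O((\log L)^{-2})$. Replacing them by $\rho$ changes the probability of any path with $N_r\le r$ by a factor $1+o(1)$, since $r\le6\log L$. We may therefore compute as if the increments were Poisson variables of mean $\rho$.

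Given $N_0=0$, the sequence $2^{N_t-t}$ is then a supermartingale, because $e^\rho\le2$. So with probability at least $1/2$ we have $N_t\le t$ for all $t$, and hence
\begin{equation}\label{eq:Norm}
\E_Y\|g_Y\|^2\gg q_0.
\end{equation}

Let $p_t(y)$ be the probability, given $N_0=0$, that $N_s\le s+D_s$ for all $s\le t$ and $N_t=t-y$. Over $t$ steps, the density of increments of mean $\rho$ with respect to increments of mean $1$ is $\rho^{N_t}e^{(1-\rho)t}$. Also $s_t=s_0e^{\rho t}$, and $(e\rho)^t=r^{3t/(2r)}\le(t+1)^{3/2}$ by convexity. Lemma \ref{lmm:Walk} thus gives
\begin{equation}\label{eq:Tilt}
s_tp_t(y)\ll s_0\rho^{-y}(1+y+D_t)^2.
\end{equation}
If adding $p$ to $X$ changes $g_Y$, then $g_Y(X)=1$ and $N_t=t+D_t$ for some $t$ with $u_p\le s_t$. Since $\sum_{u_p\le s}\pi_pu_p\ll s$, we deduce from \eqref{eq:Energy} and \eqref{eq:Tilt} that
\[\E_Y\mathcal{E}(g_Y)\ll q_0\sum_{t=0}^rs_t\Bigl(p_t(-D_t)+\frac1z\Bigr)\ll q_0s_0\sum_{t=0}^r\rho^{D_t}\ll q_0s_0.\]
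Since $s_r=1/2$ and $3\rho\ge3/e>1$, we also have
\[3^{-r}\E_Y\E[3^{|X|}g_Y^2]\ll q_0\sum_{y\ge0}3^{-y}\Bigl(p_r(y)+\frac1z\Bigr)\ll q_0s_0\sum_{y\ge0}\frac{(1+y)^2}{(3\rho)^y}\ll q_0s_0.\]
Comparing these with \eqref{eq:Norm}, we find a value of $Y$ for which $g_Y\ne0$ and
\[\mathcal{E}(g_Y)+3^{-r}\E[3^{|X|}g_Y^2]\ll s_0\|g_Y\|^2.\]
We take $f_h=g_Y/\|g_Y\|$ and use \eqref{eq:Start}.
\end{proof}

\subsection{The factor for a prime}
For the shifts in $\cI$ we use a version, in the present notation, of the weight $1/(1+At)$ of \cite{MaynardSmall}.
\begin{lmm}\label{lmm:Prime}
Let $X=X_i$ with $i\in\cI$. There is a decreasing function $f$ of $X$, with $\|f\|=1$, which has the following properties.
\begin{enumerate}
\item $J\,\E U_f\le1/4-5\epsilon$ and $J\,\E U_f^2\ll\epsilon^3$.
\item $Jf(\emptyset)^2W/(\phi(W)L)\ge(1/4-7\epsilon)\log J$.
\item The numbers $\hat f(A)\psi_A(\emptyset)/f(\emptyset)$ form a probability distribution, under which $u(A)$ has mean $O(\epsilon^3)$.
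\item $\E[e^{|X|}f^2]\ll J^{e-1}(\log J)^4$.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $\tau_0=\epsilon^{-3}$. For $\tau_1\ge2\tau_0$ put
\[\lambda=\log\frac{\tau_1}{\tau_0},\qquad Z=\int_{\tau_0}^{\tau_1}\!\!\int_{\tau_0}^{\tau_1}\frac{d\tau\,d\tau'}{\tau+\tau'}\asymp\tau_1.\]
For large $J$, the quantity $J\lambda/Z$ exceeds $1$ at $\tau_1=J\tau_0$, and it tends to $0$ as $\tau_1\to\infty$. We may therefore fix $\tau_1\ge J\tau_0$ with $J\lambda/Z=1/4-6\epsilon$. Then $\tau_1\ll J\log J$ and $\log J\le\lambda\ll\log J$. Define
\[g_\tau(X)=\prod_{p\in X}(1-e^{-\tau u_p}),\qquad g=\int_{\tau_0}^{\tau_1}g_\tau\frac{d\tau}\tau,\qquad f=\frac g{\|g\|}.\]
These functions are decreasing, and $g(\emptyset)=\lambda$.

Put $\eta=e^\gamma\log w/L$, where $\gamma$ is Euler's constant, so that $\eta\sim W/(\phi(W)L)$. For $\tau_0\le\tau\le2\tau_1$, partial summation gives
\[\sum_p\pi_pe^{-\tau u_p}=\int_{\log w/L}^{1/2}e^{-\tau u}\frac{du}u+o(1)=-\log(\eta\tau)+O(\epsilon^2).\]
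Writing $c_p=e^{-\tau u_p}$ and $c_p'=e^{-\tau'u_p}$, we deduce that
\begin{equation}\label{eq:Inner}
\E[g_\tau g_{\tau'}]=\prod_p\bigl(1-\pi_p(c_p+c_p'-c_pc_p')\bigr)=(1+O(\epsilon^2))\eta\frac{\tau\tau'}{\tau+\tau'}.
\end{equation}
Hence $\|g\|^2=(1+O(\epsilon^2))\eta Z$, and (2) follows.

We have $g_\tau=\prod_p(1-\pi_pc_p-c_p\psi_{\{p\}})$. So the numbers $\hat g_\tau(A)\hat g_{\tau'}(A)\|\psi_A\|^2/\E[g_\tau g_{\tau'}]$ describe a random set $A$ which contains each $p$ independently, with probability at most $\pi_pc_pc_p'$. For this set, $u(A)$ has mean at most $(1+o(1))/(\tau+\tau')$ and second moment $O((\tau+\tau')^{-2})$. Since $\iint(\tau+\tau')^{-2}d\tau\,d\tau'\le\lambda$, we find from \eqref{eq:Inner} that
\[\E U_f\le(1+O(\epsilon^2))\frac\lambda Z,\qquad\E U_f^2\ll\frac\lambda{\tau_0Z}.\]
This proves (1). Similarly, the numbers $\hat g_\tau(A)\psi_A(\emptyset)$ describe a random set which contains each $p$ independently with probability $\pi_pc_p$. For this set $u(A)$ has mean at most $(1+o(1))/\tau$, and averaging over $\tau$ gives (3).

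Finally $g\le\lambda g_{\tau_1}$, so by \eqref{eq:Mertens}
\[\E[e^{|X|}g^2]\le\lambda^2\exp\Bigl(\sum_p\pi_p\bigl(e\min(1,\tau_1u_p)-1\bigr)\Bigr)\ll\lambda^2\tau_1^e\eta.\]
Dividing by $\|g\|^2\asymp\eta\tau_1$ gives (4).
\end{proof}

\subsection{The weighted sum}
For $h\in\cI$ let $f_h=f$ be the function of Lemma \ref{lmm:Prime}, and for the other $h\in\cH$ let $f_h$ be that of Lemma \ref{lmm:Almost}. Fix a smooth compactly supported function $\Phi:\mathbb{R}\to[0,1]$, depending only on $\epsilon$, which is $1$ on $[0,1/4-2\epsilon]$ and $0$ on $[1/4-\epsilon,\infty)$. Write $\Phi(s)=\int\hat\Phi(\xi)e^{\mathrm{i}\xi s}d\xi$. We define
\begin{equation}\label{eq:Lambda}
\Lambda=\sum_{(A_h)}\Phi\Bigl(\sum_{h\in\cH}u(A_h)\Bigr)\prod_{h\in\cH}\hat f_h(A_h)\psi_{A_h}(X_h)=\int\hat\Phi(\xi)\prod_{h\in\cH}T_\xi f_h(X_h)\,d\xi,
\end{equation}
and let $\Lambda(n)$ be its value at $X_h=X_h(n)$.

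We first bound the size of $\Lambda$. To a family $(A_h)$ attach the integer $d=\prod_h\prod_{p\in A_h}p$. Only $d\le x^{1/4-\epsilon}$ occur in \eqref{eq:Lambda}, and each $d$ arises from at most $d^{2\kappa}$ families, since $K_p\le p^{2\kappa}$. As $\Omega(d)\le L/\log w$, Lemma \ref{lmm:Stable}(1) shows that the coefficient of each $\prod_h\psi_{A_h}$ is at most $x^{o(1)}$ in modulus. Multiplying out the $\psi_{A_h}$, we write $\Lambda$ as a combination of the functions $\prod_h\one_{B_h\subseteq X_h}$, with coefficients of modulus at most
\[x^{o(1)}\sum_{d\le x^{1/4}}d^{2\kappa-1}\le x^{\kappa/2+o(1)}.\]
As a function of $n$, each of these is either zero or the indicator of one class modulo the integer attached to $(B_h)$. Hence $\Lambda$ has type $(1/4-\epsilon,\kappa+o(1))$.

For a given $n\in(x,2x]$ there are $O(L^3/\log L)$ pairs $(h,p)$ with $p\in X_h(n)$ and $p>z$, and a family $(B_h)$ uses at most $L/(4\log z)$ of them. There are $O(JL/\log L)$ such pairs with $p\le z$. So at most $x^{3\kappa/4+o(1)}$ families contribute to $\Lambda(n)$, and
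\begin{equation}\label{eq:Sup}
\Lambda(n)^2\le x^{5\kappa/2+o(1)}.
\end{equation}

For $|h|\le x$ we define the penalties
\[V_h(n)=\begin{cases}
e^{-R(M/2)}G_e(n+h),\qquad&h\in\cI,\\
3^{-r_h}G_3(n+h),&h\in\cH\setminus\cI,\\
(k_hL^2)^{-1}G_3(n+h),&h\notin\cH.
\end{cases}\]
By Lemma \ref{lmm:Majorant}, if $V_h(n)<1$ then $n+h$ satisfies the bounds required in Theorem \ref{thrm:General} and in \eqref{eq:Far}, provided $C\ge C_1+1$. Here we use that $\log(k_hL^2)/\log3$ lies between $R(M/2)$ and $R(k_h)$ when $k_h>L^2$. These bounds also hold if $n+h$ is prime.

For a number $m>0$ to be chosen, we consider
\begin{align}
S&=\sideset{}{'}\sum\Biggl(\sum_{i\in\cI}\frac{\vartheta(n+i)}{\log3x}\Bigl(1-V^*(n)-\sum_{j\ne i}V_j(n)\Bigr)-m\Biggr)\Lambda(n)^2\nonumber\\
&=\sum_{i\in\cI}Q_1(i)-mQ_2-\sum_{i\in\cI}Q_3(i),\label{eq:S}
\end{align}
where
\begin{gather*}
Q_1(i)=\sideset{}{'}\sum\frac{\vartheta(n+i)}{\log3x}\Lambda(n)^2,\qquad Q_2=\sideset{}{'}\sum\Lambda(n)^2,\\
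Q_3(i)=\sideset{}{'}\sum\frac{\vartheta(n+i)}{\log3x}\Bigl(V^*(n)+\sum_{j\ne i}V_j(n)\Bigr)\Lambda(n)^2.
\end{gather*}
If $n$ makes a positive contribution to $S$, then more than $m$ of the $n+i$ are prime, and for one of these primes we have $V^*(n)+\sum_{j\ne i}V_j(n)<1$. Thus $n$ satisfies all the required bounds. In view of \eqref{eq:Sup}, it suffices to show that $S\gg_\epsilon x/W$ for some $m=(1/4-O(\epsilon))\log M$.

By \eqref{eq:Budget}, the factors multiplying $G_e$ and $G_3$ in the $V_j$ have bounded sum, so $\sum_{j\ne i}V_j$ has type $(\epsilon,o(1))$. Lemma \ref{lmm:Transfer} therefore applies to each of $Q_1(i)$, $Q_2$ and $Q_3(i)$. By orthogonality $\E\Lambda^2\le1$, so \eqref{eq:Model} gives
\begin{equation}\label{eq:Q2}
Q_2\le(1+o(1))x/W.
\end{equation}

Fix $i\in\cI$. Lemma \ref{lmm:Prime}(3) shows that $|T_\xi f(\emptyset)|\le f(\emptyset)$. Applying the Cauchy--Schwarz inequality to the integral in \eqref{eq:Lambda}, we find for any functions $F_h\ge0$ that
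\begin{equation}\label{eq:CS}
\E\Bigl[\Lambda^2\prod_{h\ne i}F_h(X_h)\Bigm|X_i=\emptyset\Bigr]\ll_\epsilon f(\emptyset)^2\int|\hat\Phi(\xi)|\prod_{h\ne i}\E\bigl[F_h|T_\xi f_h|^2\bigr]\,d\xi.
\end{equation}
A factor with $F_h=1$ is exactly $1$, so the size of $\cH$ causes no loss.

\subsection{The sum $Q_1$}
Let $U'$ have the law of $u(A)$ in Lemma \ref{lmm:Prime}(3), and take $U'$ and the $U_{f_h}$ to be independent. Put $U=\sum_{h\ne i}U_{f_h}$. By \eqref{eq:Lambda} and orthogonality,
\[\E[\Lambda^2\mid X_i=\emptyset]=f(\emptyset)^2\,\E_U\bigl(\E_{U'}\Phi(U+U')\bigr)^2.\]
This lies between $f(\emptyset)^2\Prob(U+U'\le1/4-2\epsilon)^2$ and $f(\emptyset)^2$.

By Lemma \ref{lmm:Prime}(1) and Chebyshev's inequality, the part of $U$ coming from $h\in\cI$ exceeds $1/4-4\epsilon$ with probability $O(\epsilon)$. By Lemma \ref{lmm:Almost} and \eqref{eq:Budget}, the rest of $U+U'$ has mean $O(e^{-C_1/e}+\epsilon^3)=O(\epsilon^2)$. It therefore exceeds $\epsilon$ with probability $O(\epsilon)$. Thus
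\[\E[\Lambda^2\mid X_i=\emptyset]=(1+O(\epsilon))f(\emptyset)^2.\]
If $\mathcal{D}$ fails, then some $p$ lies in two of the sets $X_h$. By \eqref{eq:CS} and Lemma \ref{lmm:Stable}(2), this event contributes
\[\ll_\epsilon f(\emptyset)^2\sum_{p>w}K_p^2/p^2=o(f(\emptyset)^2).\]
By \eqref{eq:Model} we conclude that
\begin{equation}\label{eq:Mi}
\Mean_i\Lambda^2=(1+O(\epsilon))f(\emptyset)^2.
\end{equation}
Since $f(\emptyset)\ge\|f\|=1$, Lemma \ref{lmm:Transfer} gives
\begin{equation}\label{eq:Q1}
Q_1(i)=(1+O(\epsilon))\frac{xf(\emptyset)^2}{\phi(W)L}.
\end{equation}

\subsection{The sum $Q_3$}
Let $j\ne i$, and let $a\in\{e,3\}$ be the base used in $V_j$. If $j\notin\cH$ we put $\cP_j=X_j=\emptyset$. Since $G_a\ll_\epsilon\sum_t2^{-t}\beta_t$, we estimate $\Mean_i[\beta_t(n+j)\Lambda^2]$, where $\beta_t(n+j)=\prod_p\beta_t(p)^{v_p(n+j)}$.

Condition on all the sets $X_h(n)$. This fixes $\Lambda$ and leaves the components of $n$ independent. Given that $p\mid n+j$, the mean of $\beta_t(p)^{v_p(n+j)}$ is
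\[\beta_t'(p)=\beta_t(p)\frac{p-1}{p-\beta_t(p)}=\beta_t(p)+O_\epsilon(1/p).\]
If $p\in\cP_h$ and $p\mid j-h$ for some $h\in\cH$, then this $h$ is unique, and $p\mid n+j$ exactly when $p\in X_h$. This includes the case $h=j$. Any other $p\in(w,x^{1/2}]$ divides $n+j$ with conditional probability at most $1/(p-K_p)$. The conditional mean of $\beta_t(n+j)$ is therefore at most
\begin{equation}\label{eq:Three}
\prod_{\substack{w<p\le x^{1/2}\\p\notin\cP_j}}\Bigl(1+\frac{\beta_t'(p)-1}{p-K_p}\Bigr)\cdot\prod_{p\in X_j}\beta_t'(p)\cdot\prod_{h\ne i,j}\ \prod_{\substack{p\in X_h\\p\mid j-h}}\beta_t'(p).
\end{equation}
We apply \eqref{eq:Model} and \eqref{eq:CS}, and treat the three factors of \eqref{eq:Three} in turn. By \eqref{eq:Mertens},
\begin{equation}\label{eq:BetaSum}
\sum_{w<p\le x^{1/2}}\frac{\beta_t'(p)-a}p\ll_\epsilon\log(t+2).
\end{equation}

The first factor is $O_\epsilon(1)$ if $j\in\cH$, by \eqref{eq:Unsifted}. If $j\notin\cH$ then $a=3$, and by \eqref{eq:BetaSum} it is at most $(t+2)^{O_\epsilon(1)}(L/\log L)^2$.

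The second factor is present only if $j\in\cH$. By Lemma \ref{lmm:Stable}(3) and \eqref{eq:BetaSum}, it contributes at most
\[(t+2)^{O_\epsilon(1)}(2+|\xi|)^{O(1)}\E[a^{|X_j|}f_j^2]\]
to the integrand of \eqref{eq:CS}.

For the third factor, write $\beta_t'(p)=1+(\beta_t'(p)-1)$, expand, and use Lemma \ref{lmm:Stable}(2). Its contribution is at most $\prod(1+O_\epsilon(1/p))$, taken over the pairs $(h,p)$ with $h\ne j$, $p\in\cP_h$ and $p\mid j-h$. Each prime occurs at most once, and there are $O(L^3)$ pairs. The sum of $1/p$ over them is thus at most $\sum_{w<p\le z}1/p+O(L^3/z)\ll_\epsilon1$, and the contribution is $O_\epsilon(1)$.

The sum over $t$ and the integral over $\xi$ now converge. Using Lemma \ref{lmm:Prime}(4) for $j\in\cI$, Lemma \ref{lmm:Almost} for $j\in\cH\setminus\cI$, and then \eqref{eq:Budget}, we obtain
\begin{align*}
\frac1{f(\emptyset)^2}\sum_{j\ne i}\Mean_i[V_j\Lambda^2]&\ll_\epsilon\frac{J^e(\log J)^4}{e^{R(M/2)}}+\sum_{j\in\cH\setminus\cI}\frac{e^{-C_1/e}}{k_j}+\sum_{j\notin\cH}\frac1{k_j(\log L)^2}\\
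&\ll_\epsilon(\log M)^{11/2-3e}+e^{-C_1/e}+o(1).
\end{align*}
The left side is therefore at most $\epsilon$ once $M$ and $C_1$ are large enough in terms of $\epsilon$. The function $V^*$ depends only on the components of $n$ at primes $p\le w$, so $\Mean_i[V^*\Lambda^2]\le\kappa\Mean_i\Lambda^2$. By \eqref{eq:Mi} and Lemma \ref{lmm:Transfer},
\begin{equation}\label{eq:Q3}
Q_3(i)\ll\epsilon\frac{xf(\emptyset)^2}{\phi(W)L}.
\end{equation}

We insert \eqref{eq:Q2}, \eqref{eq:Q1} and \eqref{eq:Q3} in \eqref{eq:S} and use Lemma \ref{lmm:Prime}(2). This gives
\[S\ge\frac xW\Bigl(\bigl(\tfrac14-O(\epsilon)\bigr)\log J-(1+o(1))m\Bigr).\]
For large $M$ we have $\log J\ge(1-\epsilon)\log M$. Hence $S\gg_\epsilon x/W$ when $m=(1/4-C_2\epsilon)\log M$, for a suitable absolute constant $C_2$. This proves Proposition \ref{prpstn:Main}, and with it Theorem \ref{thrm:General}.

\end{document}
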